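\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\WW}{\mathbb W}
\newcommand{\JJ}{\mathbb J}
\newcommand{\DD}{\mathcal D}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\oH}{\mathrm H}
\newcommand{\oU}{\mathrm U}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\begin{document}

\title[Full theta lifts]{Coincidence of algebraic and smooth full theta lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every real reductive dual pair, the smooth full theta lift of a Casselman-Wallach representation is the Casselman-Wallach globalization of its algebraic full theta lift, and that the same holds for the derived lifts in every degree. In particular the algebraic and smooth theta correspondences coincide for all dual pairs, including the quaternionic ones left open by Bao and Sun.
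\end{abstract}

\maketitle

\section{Introduction}

Howe \cite{Ho2} proved two forms of the duality theorem for real reductive dual pairs, one for Harish-Chandra modules and one for smooth representations. Bao and Sun \cite{BS} showed that the two forms give the same bijection, provided that no irreducible factor of the dual pair is quaternionic of type I. In this paper we remove the proviso. We also show that the agreement extends from the bijection to the full theta lifts and to all their derived functors. The proof treats all dual pairs at once, and rests on a Poincar\'e lemma on a bounded symmetric domain.

We keep the setting of \cite{BS}. Thus $(W,\langle\,,\,\rangle_W)$ is a finite-dimensional real symplectic space, $\tau$ is the adjoint involution of $\End_\R(W)$, and $A$, $A'$ are $\tau$-stable semisimple subalgebras of $\End_\R(W)$, each being the centralizer of the other. The dual pair is
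\[
 (G,G'):=(A\cap\Sp(W),\ A'\cap \Sp(W)).
\]
Fix an inner product $\langle\,,\,\rangle_\sigma$ on $W$ whose adjoint involution $\sigma$ commutes with $\tau$ and preserves $A$ and $A'$ (see \cite[Theorem 1.1]{BS}). Its isometries in $\Sp(W)$, $G$ and $G'$ form maximal compact subgroups $C$, $K$ and $K'$. A tilde denotes the pull-back of the metaplectic double cover of $\Sp(W)$. Gothic letters denote complexified Lie algebras, and a subscript $0$ marks the real ones.

Let $\omega$ be the smooth oscillator representation of $\wt{\Sp}(W)$ for a fixed non-trivial unitary character of $\R$, and let $\omega^\alg$ be its space of $\wt C$-finite vectors. A Casselman-Wallach representation is a smooth Fr\'echet representation $\pi$ of moderate growth whose Harish-Chandra module $\pi^\alg$ has finite length. We write $\pi^\vee$ for its contragredient, and $\hot$ for the completed projective tensor product. Homomorphisms of smooth representations are always continuous.

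Let $H$ be one of the groups $\wt G$, $\wt G'$ and $\wt G\times\wt G'$. Write $\mathscr R^\infty(H)$ for the set of isomorphism classes of irreducible Casselman-Wallach representations $\pi$ of $H$ with $\Hom_H(\omega,\pi)\neq0$. Write $\mathscr R^\alg(H)$ for the set of those for which $\pi^\alg$ is a quotient of $\omega^\alg$. The first set is contained in the second.

\begin{conj}[{\cite[Conjecture 1.2]{BS}}]\label{conj}
The equality $\mathscr R^\infty(H)=\mathscr R^\alg(H)$ holds for each of the three groups $H$.
\end{conj}

Bao and Sun derived the non-quaternionic cases, and the quaternionic pairs in a range of dimensions, mainly from the work of Sun and Zhu \cite{SZ} on conservation relations. That method detects whether a theta lift vanishes, but it does not compare the sizes of the lifts.

To formulate the finer comparison, let $X$ be a $(\f g,\wt K)$-module or a smooth Fr\'echet representation of $\wt G$. Denote by $\oH_i(\f g,\wt K;X)$ the homology of the Koszul complex $(\wedge^\bullet(\f g/\f k)\otimes X)^{\wt K}$. For smooth representations of moderate growth this is the Schwartz homology of Chen and Sun \cite[Theorem 7.7]{CS}. For a Casselman-Wallach representation $\pi$ of $\wt G$ and $i\geq 0$, put
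\[
 \Theta_i^\alg(\pi):=\oH_i(\f g,\wt K;\omega^\alg\otimes(\pi^\vee)^\alg),\qquad
 \Theta_i^\infty(\pi):=\oH_i(\f g,\wt K;\omega\hot\pi^\vee).
\]
When $i=0$ and $\pi$ is irreducible, these are the full (or big) theta lifts. The study of higher degrees was begun by Adams, Prasad and Savin \cite{APS} for $p$-adic groups. The inclusion of complexes induces a $(\f g',\wt K')$-equivariant map
\begin{equation}\label{comp}
 \Theta_i^\alg(\pi)\longrightarrow\Theta_i^\infty(\pi).
\end{equation}

Geng and Xue \cite[Theorem 1.1]{GX} recently proved that, for all dual pairs and all $\pi$ and $i$, the space $\Theta_i^\infty(\pi)$ is Hausdorff and is a Casselman-Wallach representation of $\wt G'$. (Their normalization of the covers differs from ours by character twists.) In degree zero, density then shows that \eqref{comp} maps onto the Harish-Chandra module of the target; this surjection is the comparison used by Geng and Wu \cite{GW}. As far as we know, neither injectivity in degree zero nor any comparison in higher degrees was known in general. Our main result is the following.

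\begin{thm}\label{main}
Let $(G,G')$ be any dual pair, let $\pi$ be a Casselman-Wallach representation of $\wt G$, and let $i\geq0$. Then \eqref{comp} is an isomorphism from $\Theta_i^\alg(\pi)$ onto the space of $\wt K'$-finite vectors in $\Theta_i^\infty(\pi)$. Thus $\Theta_i^\infty(\pi)$ is the Casselman-Wallach globalization of $\Theta_i^\alg(\pi)$.
\end{thm}

In degree zero we obtain the following automatic continuity theorem.

\begin{thm}\label{auto}
Let $(G,G')$ be any dual pair.
\begin{itemize}
\item[(a)] Let $\pi$ be a Casselman-Wallach representation of $\wt G$. Every $(\f g,\wt K)$-homomorphism $\omega^\alg\to\pi^\alg$ which vanishes on all but finitely many $\wt K'$-isotypic components extends to an element of $\Hom_{\wt G}(\omega,\pi)$.
\item[(b)] For every Casselman-Wallach representation $\Pi$ of $\wt G\times\wt G'$, the restriction map
\[
 \Hom_{\wt G\times\wt G'}(\omega,\Pi)\longrightarrow
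 \Hom_{\f g\times\f g',\wt K\times \wt K'}(\omega^\alg,\Pi^\alg)
\]
is bijective.
\item[(c)] Conjecture \ref{conj} holds.
\end{itemize}
\end{thm}

The finiteness condition in (a) cannot be dropped when $\Theta_0^\alg(\pi)$ is infinite-dimensional. Indeed, $\Hom_{\f g,\wt K}(\omega^\alg,\pi^\alg)$ is the whole algebraic dual of that space, and it then contains discontinuous functionals.

The theorem of Geng and Xue is used only in the last step of the proof of Theorem \ref{main}. The bijectivity of \eqref{comp} on each $\wt K'$-isotypic component (Proposition \ref{isotypic}) and Theorem \ref{auto} are independent of it.

Theorem \ref{main} is an analogue of Casselman's comparison theorem for the homology of nilradicals \cite{HT,LLY,XY}, which we do not use. General comparison problems of this kind are discussed in \cite{AGKL,Li}. Two earlier ideas enter our proof. The first is Howe's see-saw \cite[Section 3]{Ho2}, also exploited by Loke and Ma \cite{LM}: each $\wt K'$-isotypic component of $\omega$ is a lowest weight representation of a Hermitian group $M\supset G$. The second is the holomorphic extension of matrix coefficients by means of the complexified Iwasawa decomposition, due to Kr\"otz and Stanton \cite{KS}; polynomial bounds for such extensions were obtained by Simon \cite{Si}. We prove directly what we need in this direction. The new point is that, for a generalized Verma module of $M$, the dual of the smooth homology complex of an Iwasawa subalgebra of $\f g$ is a holomorphic de Rham complex with polynomial bounds on a convex domain.

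Section \ref{secM} constructs $M$ and studies its domain. Section \ref{secL} proves a comparison theorem for lowest weight modules of $M$. Theorems \ref{main} and \ref{auto} are deduced in Sections \ref{secmain} and \ref{secauto}.

\section{A Hermitian group attached to a dual pair}\label{secM}

\subsection{The group $M$}
Define $J\in\End_\R(W)$ by $\langle u,v\rangle_\sigma=\langle u,Jv\rangle_W$. Then $x^\sigma=J^{-1}x^\tau J$ for all $x$, and $J^\tau=J^\sigma=-J$. Since $\sigma$ commutes with $\tau$, the operator $J^2$ is a scalar, and after rescaling the inner product we have $J^2=-1$. Conjugation by $J$ preserves $A$ and $A'$, and $C$ is the centralizer of $J$ in $\Sp(W)$.

Give $\WW:=W\oplus W$ the symplectic form $\langle\,,\,\rangle:=\langle\,,\,\rangle_W\oplus(-\langle\,,\,\rangle_W)$, and put
\[
 \JJ:=(J,-J),\qquad \eta(u,v):=(v,u).
\]
Then $\langle\,\cdot\,,\JJ\,\cdot\,\rangle$ is an inner product on $\WW$. We again write $\tau$ and $\sigma$ for the adjoint involutions of these two forms. Let $A$ act diagonally on $\WW$. The operator $\eta$ commutes with $A$ and multiplies the symplectic form by $-1$. Define
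\[
 B:=A\oplus A\JJ\subset\End_\R(\WW),\qquad M:=B\cap\Sp(\WW).
\]
The space $B$ is a subalgebra which is stable under $\tau$ and $\sigma$, and in particular is semisimple. Hence $M$ is a real reductive algebraic group containing $G$. The centralizer $L$ of $\JJ$ in $M$ is a maximal compact subgroup, and it contains $K$. Write
\[
 \f g_0=\f k_0\oplus\f p_0\quad\text{and}\quad \f m_0=\f l_0\oplus\f r_0
\]
for the Cartan decompositions. Note that $\JJ\in\f l_0$. Let $\rho:B\to\End_\R(W)$ be the restriction to the first summand of $\WW$.

\begin{lem}\label{lemM}
The group $M$ is connected, $\f r_0=\f p_0\oplus\f p_0\JJ$, and $(\rho(M),K')$ is a dual pair in $\Sp(W)$.
\end{lem}

\begin{proof}
The centralizer of $\JJ$ in $B$ is a $\sigma$-stable complex algebra of operators on the complex Hilbert space $(\WW,\JJ)$. Its unitary group is $L$. Hence $L$ is a product of compact unitary groups, and $M$ is connected.

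We have $\f r_0=\{x\in B\mid x^\tau=-x,\ x^\sigma=x\}$. Its elements anticommute with $\JJ$, and it follows that $\f r_0\JJ=\f r_0$. Since $A$ and $A\JJ$ are both stable under $\tau$ and $\sigma$, and $\f r_0\cap A=\f p_0$, we get the second assertion.

The algebra $\rho(B)=A+AJ$ is semisimple and $\tau$-stable. Its centralizer is $B':=\{a\in A'\mid aJ=Ja\}$, and $B'\cap\Sp(W)=K'$. The centralizer of $B'$ is $\rho(B)$ by the double centralizer theorem. Finally, the kernel of $\rho$ is a $\tau$-stable direct factor of $B$, so that $\rho(M)=\rho(B)\cap\Sp(W)$.
\end{proof}

For example, in a quaternionic dual pair of type I we have $M\cong\oU(2p,2q)$ if $G=\Sp(p,q)$, and $M\cong G\times G$ if $G=\mathrm O^*(2n)$. We pass to $\WW$ in order to have the operator $\eta$, and in order that the formula for $\f r_0$ hold even when $G'$ has compact factors.

Let $\wt M$ be the pull-back of the metaplectic cover along $\rho$. It contains $\wt G$ and acts on $\omega$, and this action commutes with that of $\wt K'$. Write $\wt L_\CC$ for the complexification of the compact group $\wt L$. It is an algebraic double cover of $L_\CC$.

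\subsection{The bounded domain}
Let $\zeta$ be a square root of $-1$, and let $\WW_\pm\subset\WW_\CC$ be the eigenspace of $\JJ$ with eigenvalue $\pm\zeta$. The Hermitian form
\[
 h(u,v):=\zeta^{-1}\langle u,\bar v\rangle
\]
makes $\WW_+$ and $\WW_-$ orthogonal, and $h(u,u)=\pm|u|^2$ for $u\in\WW_\pm$. Here $|\cdot|$ is the norm coming from the inner product on $\WW$. We write $\|\cdot\|$ for the operator norm. There is a decomposition
\[
 \f m=\f r^+\oplus\f l\oplus\f r^-,\qquad \f r^\pm:=\f m\cap\Hom(\WW_\mp,\WW_\pm),
\]
in which $\f r^\pm$ are abelian. In the Fock model, $\omega^\alg$ is a polynomial ring, and one of $\f r^\pm$ raises degrees by two while the other lowers them by two. We choose $\zeta$ so that $\f r^-$ lowers degrees. The stabilizer of $\WW_-$ in $M_\CC$ is $Q:=L_\CC\exp(\f r^-)$, with Lie algebra $\f q=\f l\oplus\f r^-$. Put
\[
 \DD:=\{z\in\f r^+\mid \|z\|<1\}.
\]
This convex semialgebraic open set is Harish-Chandra's realization of $M/L$. We embed it in $M_\CC/Q$ by $z\mapsto\exp(z)Q$.

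Fix an Iwasawa decomposition $\f g_0=\f k_0\oplus\f a_0\oplus\f n_0$, and put $\f s:=\f a\oplus\f n$. Let $S_\CC$ be the connected algebraic subgroup of $M_\CC$ with Lie algebra $\f s$. By Lemma \ref{lemM},
\begin{equation}\label{dim}
 \dim\f s=\dim\f p=\dim\f r^+.
\end{equation}
For $X\in\f m$ and $z\in\f r^+$, write
\[
 \mathrm{Ad}(\exp(-z))X=X_+(z)+X_0(z)+X_-(z)\in\f r^+\oplus\f l\oplus\f r^-.
\]
The three components are polynomials in $z$.

The next lemma is closely related to the fact that the complex crown of $G/K$ lies in the open $S_\CC$-orbit (see \cite{KS,Hu}).

\begin{lem}\label{trans}
For every $z\in\DD$, the map $\f s\to\f r^+$, $X\mapsto X_+(z)$, is bijective. In particular, $\f m=\f s\oplus\f q$.
\end{lem}

\begin{proof}
By \eqref{dim} it suffices to prove injectivity. Let $X\in\f s$ satisfy $X_+(z)=0$. Then $X$ preserves the Lagrangian subspace
\[
 \WW_z:=\exp(z)\WW_-=\{u+zu\mid u\in\WW_-\}.
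\]
As $\|z\|<1$, the form $h$ is negative definite on $\WW_z$. Hence it is positive definite on the Lagrangian subspace $\eta\WW_z$, and $\WW_\CC=\eta\WW_z\oplus\WW_z$. Since $X$ commutes with $\eta$, it preserves both summands.

Let $T$ act by $1$ on $\eta\WW_z$ and by $-1$ on $\WW_z$. Then $\beta(u,v):=\zeta^{-1}\langle Tu,v\rangle$ is a symmetric bilinear form, and $X$ is skew with respect to $\beta$. For $u=u_1+u_2\neq0$ with $u_1\in\eta\WW_z$ and $u_2\in\WW_z$, we have
\[
 \mathrm{Re}\,\beta(u,\bar u)=\mathrm{Re}\,h(u_1-u_2,u_1+u_2)=h(u_1,u_1)-h(u_2,u_2)>0.
\]
Thus $\beta$ is non-degenerate on every subspace which is stable under complex conjugation.

The algebra $\f a_0\oplus\f n_0$ is triangular in a suitable real basis of $\WW$. So $X$ preserves a complete flag $0=U_0\subset U_1\subset\cdots$ of conjugation-stable subspaces of $\WW_\CC$. The lines $U_j\cap U_{j-1}^\perp$, where $\perp$ refers to $\beta$, are non-isotropic and span $\WW_\CC$. The skew operator $X$ preserves each of them, and therefore kills each of them. Hence $X=0$.
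\end{proof}

For $y\in\f r^+$, write $\partial_y$ for the holomorphic derivative in the direction $y$.

\begin{lem}\label{section}
There are holomorphic semialgebraic maps $s:\DD\to S_\CC$ and $\ell:\DD\to\wt L_\CC$ such that $s(0)=1$, $\ell(0)=1$, and
\begin{equation}\label{ode}
 (\partial_{X_+(z)}s)(z)=X\,s(z),\qquad (\partial_{X_+(z)}\ell)(z)=X_0(z)\,\ell(z)
\end{equation}
for all $X\in\f s$ and $z\in\DD$.
\end{lem}

\begin{proof}
By Lemma \ref{trans}, every $S_\CC$-orbit in $M_\CC/Q$ which meets $\DD$ is open. Since $\DD$ is connected, it lies in the orbit of the base point. The stabilizer $S_\CC\cap Q$ is an algebraic group of dimension zero, hence finite. Therefore the semialgebraic set
\[
 \{(z,s,\ell)\in\DD\times S_\CC\times\wt L_\CC\mid s\in\exp(z)\,\ell\,\exp(\f r^-)\}
\]
is a finite holomorphic covering of $\DD$. (In the product, $\ell$ stands for its image in $L_\CC$.) As $\DD$ is convex, the connected component of $(0,1,1)$ is the graph of a holomorphic map $(s,\ell)$. Connected components of semialgebraic sets are semialgebraic \cite[Section 2.4]{BCR}, so this map is semialgebraic.

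We have $\exp(tX)\exp(z)=\exp(z)\exp(t(X_+(z)+X_0(z)+X_-(z)))$. Hence, for small $t$,
\[
 \exp(tX)s(z)\in\exp(z_t)\,\ell_t\,\exp(\f r^-),
\]
where the curves $z_t$ and $\ell_t$ start at $z$ and $\ell(z)$, with velocities $X_+(z)$ and $X_0(z)\ell(z)$. By continuity, $(z_t,\exp(tX)s(z),\ell_t)$ stays on the graph. Differentiation at $t=0$ gives \eqref{ode}.
\end{proof}

\section{Lowest weight modules}\label{secL}

We use the Casselman-Wallach theorem in the following form (see \cite{Ca}, \cite[Chapter 11]{Wa2}, \cite{BK}). For a real reductive group, $\pi\mapsto\pi^\alg$ is an equivalence from Casselman-Wallach representations to Harish-Chandra modules of finite length. Its inverse $V\mapsto V^\infty$ is exact, and $V^\infty$ is a nuclear space. Every homomorphism from $V$ into a smooth Fr\'echet representation of moderate growth extends to $V^\infty$.

\subsection{Holomorphic functions of moderate growth}
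Let $\mathscr A$ be the algebra of holomorphic functions $f$ on $\DD$ such that
\[
 \sup_{z\in\DD}\,(1-\|z\|)^r|f(z)|<\infty\quad\text{for some }r\geq0.
\]
It is stable under differentiation, by Cauchy's estimates.

\begin{lem}\label{growth}
\begin{itemize}
\item[(a)] Every holomorphic semialgebraic function $f$ on $\DD$ lies in $\mathscr A$. If $f$ has no zero, then $f^t:=\exp(t\log f)\in\mathscr A$ for all $t\in\CC$ and every holomorphic branch of $\log f$.
\item[(b)] The holomorphic de Rham complex $\mathscr A\otimes\wedge^\bullet(\f r^+)^*$ is exact in positive degrees, and its cohomology in degree zero consists of the constants.
\end{itemize}
\end{lem}

\begin{proof}
(a) The function $x\mapsto\max\{|f(z)|\mid\|z\|\leq1-1/x\}$ on $[1,\infty)$ is increasing and semialgebraic. So it has polynomial growth \cite[Section 2.6]{BCR}, and $f\in\mathscr A$. If $f$ has no zero, then likewise $1/f\in\mathscr A$. It remains to show that $\mathrm{Im}\log f$ is bounded. The four semialgebraic sets $\{\pm\mathrm{Re}f>0\}$ and $\{\pm\mathrm{Im}f>0\}$ cover $\DD$ and have finitely many connected components. On each component, $\mathrm{Im}\log f$ varies by at most $\pi$.

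(b) The radial homotopy operator sends an $i$-form $\alpha$, $i\geq1$, to the form
\[
 z\mapsto\int_0^1t^{i-1}\alpha_{tz}(z,\,\cdot\,,\dots,\,\cdot\,)\,dt .
\]
It preserves the growth condition, because $1-\|tz\|\geq1-\|z\|$.
\end{proof}

\subsection{Generalized Verma modules}
Let $\mathscr L$ be the category of finitely generated $(\f m,\wt L)$-modules on which $\f r^-$ acts locally nilpotently. For a finite-dimensional $(\f q,\wt L)$-module $F$, put
\[
 N(F):=\oU(\f m)\otimes_{\oU(\f q)}F=\mathrm S(\f r^+)\otimes F.
\]
This module lies in $\mathscr L$, and every object of $\mathscr L$ is a quotient of such a module. The eigenspaces of $\JJ$ in $N(F)$ are finite-dimensional. So the objects of $\mathscr L$ are admissible, and hence are Harish-Chandra modules of finite length. The category $\mathscr L$ is closed under taking submodules.

In this subsection we assume that $\f r^-$ acts trivially on $F$. To a linear functional $\lambda$ on $N(F)$, attach the $F^*$-valued formal power series $f_\lambda$ on $\f r^+$ given by
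\[
 f_\lambda(z)(v):=\sum_{k\geq0}\frac{\lambda(z^k\otimes v)}{k!},\qquad v\in F.
\]
This identifies the algebraic dual of $N(F)$ with the space of all such series. The formal identity $Xe^z=e^z(X_+(z)+X_0(z)+X_-(z))$ gives
\begin{equation}\label{action}
 f_{\lambda\circ X}(z)=(\partial_{X_+(z)}f_\lambda)(z)+f_\lambda(z)\circ X_0(z),\qquad X\in\f m.
\end{equation}

The following description of distribution vectors is a standard consequence of the Casselman-Wallach theorem. We include the argument.

\begin{lem}\label{dual}
The map $\lambda\mapsto f_\lambda$ identifies the continuous dual of $N(F)^\infty$ with $\mathscr A\otimes F^*$.
\end{lem}

\begin{proof}
We recall the holomorphic model (see \cite[Chapter II]{Sa}). There are smooth maps $z:\wt M\to\DD$ and $\kappa:\wt M\to\wt L_\CC$, with $z$ surjective and $\kappa$ the identity on $\wt L$, such that the image of $m$ in $M_\CC$ lies in $\exp(z(m))\kappa(m)\exp(\f r^-)$. The formula
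\[
 \phi(m)=f(z(m))\circ\kappa(m)
\]
is a bijection between the holomorphic maps $f:\DD\to F^*$ and the smooth maps $\phi:\wt M\to F^*$ satisfying
\begin{equation}\label{hol}
 \phi(ml)=\phi(m)\circ l\quad(l\in\wt L),\qquad R_Y\phi=0\quad(Y\in\f r^-).
\end{equation}
Here $R$ denotes right differentiation. The Taylor series of $f$ at $0$ is $\sum_k(R_z^k\phi)(1)/k!$.

Let $m=\exp(Y)l$ with $Y\in\f r_0$ and $l\in\wt L$. The operator $Y$ is self-adjoint and exchanges $\WW_+$ and $\WW_-$. Block multiplication gives $z(m)=\tanh(Y)|_{\WW_-}$, and shows that $\kappa(\exp Y)$ acts on $\WW_\pm$ by $(\cosh Y)^{\mp1}$. Thus $\|m\|=e^{\|Y\|}$ and $\|z(m)\|=\tanh\|Y\|$. It follows that $(1-\|z(m)\|)^{-1}$ is comparable to $\|m\|^2$. Also, the norms of $\kappa(m)^{\pm1}$ on $F$ are $O(\|m\|^r)$ for some $r$. Therefore $f\in\mathscr A\otimes F^*$ if and only if $\phi(m)=O(\|m\|^r)$ for some $r$.

If $\lambda$ is a continuous functional on $N(F)^\infty$, then $\phi(m)(v):=\lambda(mv)$ satisfies \eqref{hol} and has this growth. The corresponding $f$ has Taylor series $f_\lambda$. Hence $f_\lambda\in\mathscr A\otimes F^*$.

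Conversely, let $f\in\mathscr A\otimes F^*$, so that $\phi(m)=O(\|m\|^r)$. By \eqref{hol},
\[
 N(F)\to C^\infty(\wt M),\qquad u\otimes v\mapsto R_u\phi_v,\quad\text{where }\phi_v(m):=\phi(m)(v),
\]
is an $(\f m,\wt L)$-homomorphism. In particular, $\phi_v$ is right $\wt L$-finite and finite under the center of $\oU(\f m)$. By \cite[Theorem 1]{HC}, $\phi_v=\phi_v*\alpha$ for some $\alpha\in C_c^\infty(\wt M)$. So all right derivatives of $\phi_v$ are $O(\|m\|^r)$, with the same $r$. The smooth functions with this property form, under right translation, a smooth Fr\'echet representation of moderate growth. The above homomorphism therefore extends continuously to $N(F)^\infty$. Composing it with evaluation at $1$, we get a continuous functional $\lambda$ with $f_\lambda=f$.
\end{proof}

We now come to the main step of the paper.

\begin{prop}\label{verma}
Let $\chi$ be a one-dimensional $\f s$-module, and let $V$ be either $N(F)$ or $N(F)^\infty$. Then $\oH_i(\f s,V\otimes\chi)=0$ for $i>0$, and the natural map $F\otimes\chi\to\oH_0(\f s,V\otimes\chi)$ is bijective.
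\end{prop}

\begin{proof}
Since $\f m=\f s\oplus\f q$, the $\oU(\f s)$-module $N(F)\otimes\chi$ is freely generated by $F\otimes\chi$. This settles the first case.

Let $V=N(F)^\infty$. The assertion is the exactness of the complex of Fr\'echet spaces
\begin{equation}\label{cone}
 \cdots\to\wedge^2\f s\otimes V\otimes\chi\to\f s\otimes V\otimes\chi\to(V/F)\otimes\chi\to0,
\end{equation}
together with the equality $(F\otimes\chi)\cap\f s(V\otimes\chi)=0$. We compute the continuous dual of the Koszul complex $\wedge^\bullet\f s\otimes V\otimes\chi$. By Lemma \ref{dual} and \eqref{action}, it is the Chevalley-Eilenberg complex $\Hom(\wedge^\bullet\f s,\mathscr A\otimes F^*)$, where $X\in\f s$ acts by $-D_X$ and
\[
 (D_Xf)(z):=(\partial_{X_+(z)}f)(z)+f(z)\circ(X_0(z)+\chi(X)).
\]

Since $[\f s,\f s]=\f n$, we may write $\chi=\sum_jt_j\,d\chi_j$, where $t_j\in\CC$ and the $\chi_j$ are algebraic characters of $S_\CC$. With $s$ and $\ell$ as in Lemma \ref{section}, define
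\[
 \Psi(z):=\prod_j\chi_j(s(z))^{t_j}\cdot\ell(z)|_F\in\mathrm{GL}(F),
\]
using the branches for which $\Psi(0)=1$. The group $\wt L_\CC$ acts algebraically on $F$. So, by Lemma \ref{growth}(a), the matrix entries of $\Psi$ and $\Psi^{-1}$ lie in $\mathscr A$. By \eqref{ode}, $\partial_{X_+(z)}\Psi=(X_0(z)+\chi(X))\Psi$, and therefore
\[
 \partial_{X_+(z)}(f\circ\Psi)=(D_Xf)\circ\Psi .
\]
Thus the automorphism $f\mapsto f\circ\Psi$ of $\mathscr A\otimes F^*$ carries the action of $X$ to the action of the vector field $\xi_X:=-\partial_{X_+(z)}$.

The map $X\mapsto\xi_X$ is a homomorphism from $\f s$ to the Lie algebra of polynomial vector fields. By Lemma \ref{trans}, it sends a basis of $\f s$ to a frame on $\DD$. The determinant of this frame is a polynomial with no zero on $\DD$, so it is a unit of $\mathscr A$ by Lemma \ref{growth}(a). By the invariant formula for the exterior derivative, evaluation of forms on the fields $\xi_X$ is therefore an isomorphism of complexes
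\[
 \mathscr A\otimes\wedge^\bullet(\f r^+)^*\otimes F^*\xrightarrow{\ \sim\ }\Hom(\wedge^\bullet\f s,\mathscr A\otimes F^*).
\]
Here the left side is the de Rham complex, and $\f s$ acts on the right side through the $\xi_X$.

By Lemma \ref{growth}(b), the dual of the Koszul complex is exact in positive degrees. Its cocycles of degree zero are the functions $v^*\circ\Psi^{-1}$, $v^*\in F^*$. Since $f_\lambda(0)=\lambda|_F$, restriction to $F\otimes\chi$ maps these cocycles bijectively onto $(F\otimes\chi)^*$. This gives $(F\otimes\chi)\cap\f s(V\otimes\chi)=0$. It also shows that the continuous dual of \eqref{cone} is exact.

Consequently the transposes of the differentials in \eqref{cone} have weak-$*$ closed images, these images being kernels. By the closed range theorem for Fr\'echet spaces, the differentials in \eqref{cone} have closed images. The Hahn-Banach theorem now shows that \eqref{cone} is exact.
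\end{proof}

\subsection{Comparison of $\f s$-homologies}

\begin{prop}\label{shom}
Let $V\in\mathscr L$, and let $E$ be a finite-dimensional $\f s$-module. Then for all $i$, the natural maps
\[
 \oH_i(\f s,V\otimes E)\to\oH_i(\f s,V^\infty\otimes E)\quad\text{and}\quad
 \oH^i(\f s,V\otimes E)\to\oH^i(\f s,V^\infty\otimes E)
\]
are isomorphisms of finite-dimensional spaces.
\end{prop}

\begin{proof}
By Poincar\'e duality, which twists $E$ by a character, it suffices to treat homology. By Lie's theorem we may assume that $\dim E=1$. Put
\[
 T_i(V):=\oH_i(\f s,(V^\infty/V)\otimes E).
\]
Bijectivity in all degrees means that $T_i(V)=0$ for all $i$. The functor $V\mapsto V^\infty/V$ is exact, so the $T_i$ fit into long exact sequences.

Choose an exact sequence $0\to V'\to N(F)\to V\to0$ in $\mathscr L$, where $F$ is a finite-dimensional $(\f q,\wt L)$-module. The eigenspaces of $\JJ$ give a filtration of $F$ on whose graded pieces $\f r^-$ acts trivially. So Proposition \ref{verma} shows that all $T_i(N(F))$ vanish, and that all $\oH_i(\f s,N(F)\otimes E)$ are finite-dimensional. Hence $T_i(V)\cong T_{i-1}(V')$. Since $T_{-1}=0$, induction on $i$, for all $V\in\mathscr L$ simultaneously, gives $T_i(V)=0$. The same induction gives finite-dimensionality, by the exact sequence
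\[
 \oH_i(\f s,N(F)\otimes E)\to\oH_i(\f s,V\otimes E)\to\oH_{i-1}(\f s,V'\otimes E).\qedhere
\]
\end{proof}

\section{A proof of Theorem \ref{main}}\label{secmain}

Let $Z$ be the centralizer of $\f a_0$ in $\wt K$, and let $P:=Z\exp(\f a_0)\exp(\f n_0)$, a minimal parabolic subgroup of $\wt G$. By Casselman's embedding theorem \cite[Section 4.2]{Wa1} and the Casselman-Wallach theorem, every Casselman-Wallach representation of $\wt G$ is isomorphic to a closed subrepresentation of
\[
 \mathrm{Ind}_P^{\wt G}E:=\{\varphi\in C^\infty(\wt G,E)\mid\varphi(pg)=p\,\varphi(g),\ p\in P,\ g\in\wt G\}
\]
for some finite-dimensional representation $E$ of $P$. The reduction to these representations in the next proof is a standard device; compare \cite{HT,GX}.

\begin{prop}\label{ghom}
Let $V\in\mathscr L$, and let $\pi$ be a Casselman-Wallach representation of $\wt G$. Then for all $i$, the natural map
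\[
 \oH_i(\f g,\wt K;V\otimes\pi^\alg)\to\oH_i(\f g,\wt K;V^\infty\hot\pi)
\]
is an isomorphism of finite-dimensional spaces.
\end{prop}

\begin{proof}
Poincar\'e duality \cite[Chapter III]{KV} identifies $\oH_i(\f g,\wt K;X)$ with $\oH^{n-i}(\f g,\wt K;X\otimes\wedge^n\f p)$, naturally in $X$, where $n=\dim\f p$. Here $\wedge^n\f p$ is a character of the component group of $\wt G$, which we may absorb into $\pi$. So it suffices to prove the assertion for cohomology.

First let $\pi=\mathrm{Ind}_P^{\wt G}E$. Restriction of cochains to $\f s$, followed by evaluation $\pi\to E$ at the identity, gives a commutative diagram of complexes
\[
\begin{array}{ccc}
 \Hom_{\wt K}(\wedge^\bullet(\f g/\f k),V\otimes\pi^\alg)&\longrightarrow&\Hom(\wedge^\bullet\f s,V\otimes E)^Z\\[2pt]
 \downarrow&&\downarrow\\[2pt]
 \Hom_{\wt K}(\wedge^\bullet(\f g/\f k),V^\infty\hot\pi)&\longrightarrow&\Hom(\wedge^\bullet\f s,V^\infty\otimes E)^Z.
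\end{array}
\]
Both horizontal arrows are bijective, by Frobenius reciprocity. Indeed, $\f s\cong\f g/\f k$ as $Z$-modules, and $V^\infty\hot\pi$ is the space of smooth functions $\wt K\to V^\infty\otimes E$ that are left $Z$-equivariant for the action on $E$. The inverse of the lower arrow sends $c$ to the cochain
\[
 w\mapsto\big(k\mapsto(k^{-1}\otimes1)\,c(kw)\big).
\]
This takes values in $V\otimes\pi^\alg$ when $c$ takes values in $V\otimes E$. Averaging over the compact group $Z$ shows that taking $Z$-invariants commutes with taking cohomology. The assertion for $\pi$ now follows from Proposition \ref{shom}.

For general $\pi$, let $\mathcal Q(\pi)$ be the quotient of the space of $\wt K$-finite vectors in $V^\infty\hot\pi$ by $V\otimes\pi^\alg$. By nuclearity, $\pi\mapsto V^\infty\hot\pi$ is exact, and hence so is $\mathcal Q$. Choose an exact sequence $0\to\pi\to I\to\pi_1\to0$ with $I=\mathrm{Ind}_P^{\wt G}E$. We have just shown that $\mathcal Q(I)$ has no cohomology, so that
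\[
 \oH^i(\f g,\wt K;\mathcal Q(\pi))\cong\oH^{i-1}(\f g,\wt K;\mathcal Q(\pi_1)).
\]
By induction on $i$, these spaces vanish for all $\pi$. This proves bijectivity. Finite-dimensionality follows by the same induction from the long exact sequence for $V\otimes(\cdot)^\alg$.
\end{proof}

For an irreducible representation $\mu$ of $\wt K'$, let $e_\mu$ be the $\mu$-isotypic projector on $\omega$. It is continuous, preserves $\omega^\alg$, and commutes with $\wt M$. So it also acts on $\Theta_i^\alg(\pi)$ and $\Theta_i^\infty(\pi)$.

\begin{prop}\label{isotypic}
For all $\pi$, $i$ and $\mu$, the map \eqref{comp} restricts to an isomorphism $e_\mu\Theta_i^\alg(\pi)\to e_\mu\Theta_i^\infty(\pi)$. These spaces are finite-dimensional, and the second one is Hausdorff.
\end{prop}

\begin{proof}
By Lemma \ref{lemM}, $(\rho(M),K')$ is a dual pair with a compact member. Howe's theorem for such pairs (\cite{Ho1}, \cite[Section 3]{Ho2}) says that $V:=e_\mu\omega^\alg$ is zero or a finite multiple of an irreducible $(\f m,\wt L)$-module. Since $\f r^-$ lowers degrees, $V\in\mathscr L$.

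The element $\JJ\in\f l_0$ acts on $\omega$ as $J\in\f{sp}(W)$ does. The eigenspaces of $J$ in $\omega$ are the spaces of homogeneous polynomials in the Fock model. Hence $V$ is exactly the space of $\wt L$-finite vectors in $e_\mu\omega$. As $e_\mu\omega$ is a smooth Fr\'echet representation of $\wt M$ of moderate growth, it follows that $e_\mu\omega=V^\infty$.

The idempotent $e_\mu$ cuts out direct summands of the two Koszul complexes. Thus the map in question is
\[
 \oH_i(\f g,\wt K;V\otimes(\pi^\vee)^\alg)\to\oH_i(\f g,\wt K;V^\infty\hot\pi^\vee),
\]
and Proposition \ref{ghom} applies. The last assertion holds because a continuous linear map of Fr\'echet spaces whose image has finite codimension has closed image.
\end{proof}

We can now finish the proof of Theorem \ref{main}. The module $\Theta_i^\alg(\pi)$ is the direct sum of the spaces $e_\mu\Theta_i^\alg(\pi)$. By \cite[Theorem 1.1]{GX}, $\Theta_i^\infty(\pi)$ is a Casselman-Wallach representation of $\wt G'$, and its space of $\wt K'$-finite vectors is the direct sum of the spaces $e_\mu\Theta_i^\infty(\pi)$. The theorem follows from Proposition \ref{isotypic}.

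\section{A proof of Theorem \ref{auto}}\label{secauto}

We need the following well-known fact.

\begin{lem}\label{pairing}
Let $X$ be a smooth Fr\'echet representation of moderate growth of a real reductive group $H$, and let $\Pi$ be a Casselman-Wallach representation of $H$. Every continuous invariant bilinear form on $X\times\Pi^\vee$ is given by $(x,v)\mapsto\langle\varphi(x),v\rangle$ for some $\varphi\in\Hom_H(X,\Pi)$.
\end{lem}

\begin{proof}
Let $X_0$ be the left kernel of the form. The form embeds the Harish-Chandra module of $X/X_0$ into $\Pi^\alg$. So $X/X_0$ is a Casselman-Wallach representation, and the embedding extends to a homomorphism $X/X_0\to\Pi$. By density, this homomorphism induces the given form.
\end{proof}

\subsection{Proof of (a)}
Let $\varphi$ be as in the statement, so that $\varphi=\varphi\circ e$ for a finite sum $e$ of projectors $e_\mu$. Pairing with $(\pi^\vee)^\alg$ turns $\varphi$ into a linear functional on $e\Theta_0^\alg(\pi)$. By Proposition \ref{isotypic}, this is a continuous functional on $e\Theta_0^\infty(\pi)$. It therefore gives a continuous $\wt G$-invariant functional on $\omega\hot\pi^\vee$ which extends $x\otimes v\mapsto\langle\varphi(x),v\rangle$. By Lemma \ref{pairing}, $\varphi$ extends to $\omega$.

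\subsection{Proof of (b)}
The restriction map is injective because $\omega^\alg$ is dense in $\omega$. We prove that it is surjective.

First assume that $\Pi=\pi\hot\pi'$, where $\pi$ and $\pi'$ are Casselman-Wallach representations of $\wt G$ and $\wt G'$. Let $\overline\Theta$ be the maximal Hausdorff quotient of $\Theta_0^\infty(\pi)$. It is a smooth Fr\'echet representation of $\wt G'$ of moderate growth. Since each $e_\mu\Theta_0^\infty(\pi)$ is Hausdorff, Proposition \ref{isotypic} identifies the space of $\wt K'$-finite vectors in $\overline\Theta$ with $\Theta_0^\alg(\pi)$. This module has finite length: for irreducible $\pi$ this is part of \cite[Theorem 2.1]{Ho2}, and the general case follows by right exactness of coinvariants. Hence $\overline\Theta=\Theta_0^\alg(\pi)^\infty$.

A homomorphism $\varphi:\omega^\alg\to\pi^\alg\otimes\pi'^\alg$ gives, by contraction with $(\pi^\vee)^\alg$, a $(\f g',\wt K')$-homomorphism $\Theta_0^\alg(\pi)\to\pi'^\alg$. This extends to a homomorphism $\overline\Theta\to\pi'$. The composite
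\[
 \omega\hot\pi^\vee\to\overline\Theta\to\pi'
\]
defines a continuous $\wt G\times\wt G'$-invariant form on $\omega\times\Pi^\vee$. On $\omega^\alg\times(\Pi^\vee)^\alg$ it agrees with the form given by $\varphi$. By Lemma \ref{pairing}, $\varphi$ extends to $\omega$.

In general, $\Pi$ is a closed subrepresentation of a representation induced from a finite-dimensional representation $E$ of $P\times P'$, where $P'$ is a minimal parabolic subgroup of $\wt G'$. Let $\mathcal B\subset\End(E)$ be the algebra spanned by $P$. The map $v\mapsto(b\mapsto bv)$ embeds $E$ into the outer tensor product $\mathcal B^*\otimes E$, where $P$ acts on $\mathcal B^*$ by right translation and $P'$ acts on $E$. Hence $\Pi$ is a closed subrepresentation of some $\pi\hot\pi'$. By the first case, every homomorphism $\omega^\alg\to\Pi^\alg$ extends to a homomorphism $\omega\to\pi\hot\pi'$. By density, its image lies in $\Pi$.

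\subsection{Proof of (c)}
For $H=\wt G\times\wt G'$, the equality follows from (b). Let $\pi\in\mathscr R^\alg(\wt G)$, and let $\varphi:\omega^\alg\to\pi^\alg$ be a nonzero $(\f g,\wt K)$-homomorphism. Then $\varphi\circ e_\mu\neq0$ for some $\mu$, and this homomorphism extends to $\omega$ by (a). Hence $\pi\in\mathscr R^\infty(\wt G)$. The case $H=\wt G'$ follows by exchanging $G$ and $G'$. This completes the proof of Theorem \ref{auto}.

\end{document}
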